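\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\tA}{\widetilde A}
\newcommand{\W}{\mathbf W}

\title[Harnack inequality and continuity in arbitrary Orlicz spaces]{Harnack inequality and continuity of solutions to elliptic equations in arbitrary Orlicz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
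The De Giorgi--Nash--Moser theory is developed for quasilinear equations with measurable coefficients whose growth is given by an arbitrary $N$-function $A$. Neither the $\Delta_2$-condition nor the $\nabla_2$-condition is assumed. A Harnack inequality and two-sided Wolff potential bounds hold for every $A$, with constants depending only on the dimension and on the ellipticity. The solutions to all such equations are continuous if and only if $\int^\infty \frac{\tA(s)}{\tA(Ls)}\frac{ds}s=\infty$ for every $L>1$, where $\tA$ is the Young conjugate of $A$. In particular, fast growth never obstructs continuity, whereas minimizers of $\int c(x)|\nabla u|\log(1+|\nabla u|)\,dx$, with $c$ bounded between positive constants, can be discontinuous. Continuity up to the boundary follows for Dirichlet, Neumann and Robin problems.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the pointwise behaviour of weak solutions to the equation
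\begin{equation}\label{eq}
-\dv\big(\cA(x,u,\nabla u)\big)=\mu\quad\text{in }\Om,
\end{equation}
where $\Om\subset\R^n$ is open, $n\ge2$, and $\mu$ is a Radon measure. The function $\cA\colon\Om\times\R\times\R^n\to\R^n$ is either Borel or Carath\'eodory. Its ellipticity and growth are expressed by the single inequality
\begin{equation}\label{hp}
\cA(x,t,\xi)\cdot\xi\ \ge\ A\Big(\frac{|\xi|}\Lambda\Big)+\tA\Big(\frac{|\cA(x,t,\xi)|}\Lambda\Big)-A(\tau)
\end{equation}
for a.e. $x$ and all $t,\xi$. Here $A$ is an $N$-function, $\tA$ is its Young conjugate, and $\Lambda\ge1$ and $\tau\ge0$ are constants. Conditions of this form are standard in non-reflexive Orlicz spaces \cite{CGSW}. They hold with $\tau=0$ if $\cA=\nabla_\xi F$, where $F$ is convex in $\xi$ and $A(|\xi|/\Lambda)\le F\le A(\Lambda|\xi|)$. They also hold if $\cA\cdot\xi\ge A(|\xi|)$ and $|\cA|\le \frac\Lambda2A(|\xi|)/|\xi|$, with $\Lambda\geq2$. The model is
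\begin{equation}\label{model}
-\dv\Big(c(x)A'(|\nabla u|)\frac{\nabla u}{|\nabla u|}\Big)=0,\qquad 1\le c(x)\le\Lambda,
\end{equation}
with a measurable coefficient $c$.

The theory of boundedness for such equations does not need $A$ to resemble a power. This goes back to Talenti \cite{Ta} and Cianchi \cite{Ci97}. Barletta, Cianchi and Marino \cite{BCM} proved global boundedness for Dirichlet, Neumann and Robin problems with general Young functions and critical lower-order terms; see \cite{CS} for local results. As recalled in \cite{BCM}, boundedness matters because it is the first step towards finer regularity. The question addressed here is whether the next steps, the Harnack inequality and continuity, can be taken in the same generality.

For powers these steps are classical \cite{DG,Na,Mo,LU,Se}, and the pointwise estimates for measure data are due to Kilpel\"ainen and Mal\'y \cite{KM}. Lieberman \cite{Li} extended H\"older continuity and the Harnack inequality to functions $A$ satisfying both the $\Delta_2$-condition and the $\nabla_2$-condition. Minimizers are treated in \cite{MN,MP,HHT}, and potential estimates in \cite{Ma,CGZ}, again under doubling assumptions. Outside this class, the results known to us concern two situations. In the first, $A$ grows so fast that an embedding or monotonicity argument applies \cite{Ci96,CC,HHJ}. In the second, the coefficients are regular, as in the Schauder theory at nearly linear growth \cite{DM,DDH}.

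We remove both conditions. Set $b(t)=A(t)/t$. We show that nonnegative solutions to \eqref{eq}, with $\mu=0$ and $\tau=0$, satisfy
\begin{equation}\label{introH}
b\Big(\frac{\sup_{B_R}u}{\kappa R}\Big)\le\kappa\, b\Big(\frac{\inf_{B_R}u}{R}\Big)
\end{equation}
for \emph{every} $N$-function $A$, with $\kappa$ depending only on $n$ and $\Lambda$. The Kilpel\"ainen--Mal\'y estimates have an equally general form. Continuity, on the other hand, may fail. It holds for all equations in the class \eqref{hp} if and only if
\begin{equation}\label{crit}
\int^\infty\frac{\tA(s)}{\tA(Ls)}\,\frac{ds}s=\infty\qquad\text{for every }L>1 .
\end{equation}
This is an integrated form of the $\nabla_2$-condition, and it is the same in all dimensions. When it fails, a bounded discontinuous solution exists already for the model equation \eqref{model}.

The usual proofs of the Harnack inequality need the $\Delta_2$-condition to absorb steep cut-off functions, and the $\nabla_2$-condition to exclude thin transition layers. We avoid both by using \eqref{hp} only through a family of inequalities of linear growth, depending on a parameter $T$ (Lemma \ref{lem:basic}). The parameter is then chosen as a function of the solution. This leads to a substitute for Moser's logarithm of $u$. For powers, it is related to the substitution $(p-1)\log u$ used in \cite{RMo} for the inverse mean curvature flow. The cut-off functions also depend on the solution, as in \cite{Ko}. Finally, the De Giorgi iteration is run on the $L^1$ norm of the flux $\cA(x,u,\nabla u)$ rather than on the energy. The passage from one scale to the next in the potential estimates follows the plan of \cite{KM}.

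\section{Young functions and weak solutions}\label{sec:back}

We write $B_r(x)$ for open balls, and $B_r$ when the centre is fixed. The symbols $\sup$, $\inf$ and $\osc$ are understood in the essential sense, and $n'=\frac n{n-1}$.

\subsection{Young functions}

Throughout, $A$ is an $N$-function. This means that $A\colon[0,\infty)\to[0,\infty)$ is convex and vanishes only at $0$, and that
\[
b(t)=\frac{A(t)}t
\]
tends to $0$ as $t\to0^+$ and to $\infty$ as $t\to\infty$. With $b(0)=0$, the function $b$ is an increasing homeomorphism of $[0,\infty)$. The conjugate $\tA(s)=\sup_{t\ge0}(st-A(t))$ is again an $N$-function. We denote by $A'$ the left derivative of $A$. Convexity and the identity $st-A(t)=t(s-b(t))$ give
\begin{equation}\label{conj}
b(t)\le A'(t)\le2b(2t),\qquad \tA(s)\le s\,b^{-1}(s)\le\tA(2s).
\end{equation}

One writes $A\in\Delta_2$ near infinity [globally] if $A(2t)\le cA(t)$ for some $c$ and for large [all] $t$. One writes $A\in\nabla_2$ if $\tA\in\Delta_2$. By \eqref{conj}, $A\in\nabla_2$ near infinity [globally] if and only if $b^{-1}(2s)\le c\,b^{-1}(s)$ for some $c$ and for large [all] $s$.

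For $L>1$, define the increasing function
\[
\lambda_L(t)=b^{-1}\big(b(t)/L\big)\quad\text{for }t\ge0 .
\]
It is the slope that carries a flux $L$ times smaller than the slope $t$.

\begin{lemma}\label{lem:equiv}
Condition \eqref{crit} fails if and only if
\begin{equation}\label{conv}
\int^\infty\lambda_L(t)\,\frac{dt}{t^2}<\infty\quad\text{for some }L>1.
\end{equation}
If \eqref{conv} holds, then $\lambda_L(t)/t\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The last assertion follows from
\begin{equation}\label{piece}
\int_t^{2t}\lambda_L(z)\,\frac{dz}{z^2}\ge\frac{\lambda_L(t)}{2t}.
\end{equation}
Both integrands in \eqref{crit} and \eqref{conv} decrease with $L$, so we may restrict ourselves to $L=2^j$ with $j$ large. Set $\beta_k=b^{-1}(2^k)$. By \eqref{conj}, for $2^k\le s\le2^{k+1}$ the ratio $\tA(s)/\tA(2^js)$ lies between $2^{-j-2}\beta_{k-1}/\beta_{k+j+1}$ and $2^{-j+2}\beta_{k+1}/\beta_{k+j-1}$. Hence \eqref{crit} fails if and only if $\sum_{k\ge0}\beta_k/\beta_{k+j}<\infty$ for some $j$.

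Suppose that this series converges, and let $L=2^{j+1}$. Then $\lambda_L\le\beta_k$ on $[\beta_{k+j},\beta_{k+j+1}]$, and \eqref{conv} follows.

Conversely, suppose that \eqref{conv} holds with $L=2^j$. Since $\lambda_L(\beta_{k+j})=\beta_k$, we have $\beta_{k+j}\ge2\beta_k$ for large $k$. Thus each point lies in at most $j$ of the intervals $(\beta_k,2\beta_k)$ with $k$ large. Summing \eqref{piece} over $t=\beta_{k+j}$ shows that the series converges.
\end{proof}

\subsection{Weak solutions}

A function $u\in W^{1,1}_{\rm loc}(\Om)$ is a \emph{weak solution} to \eqref{eq} if $\cA(x,u,\nabla u)\cdot\nabla u\in L^1_{\rm loc}(\Om)$ and \eqref{eq} holds in the sense of distributions. Only the relation between $u$ and its flux will matter, so we use the following terminology.

Let $D$ be open, let $u\in W^{1,1}_{\rm loc}(D)$, and let $\sigma\colon D\to\R^n$ be measurable. The pair $(u,\sigma)$ is \emph{admissible} in $D$ if $\sigma\cdot\nabla u\in L^1_{\rm loc}(D)$ and
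\begin{equation}\label{adm}
\sigma\cdot\nabla u\ge A(|\nabla u|/\Lambda)+\tA(|\sigma|/\Lambda)-A(\tau)\quad\text{a.e. in }D .
\end{equation}
In this case $A(|\nabla u|/\Lambda)$, $\tA(|\sigma|/\Lambda)$ and $|\sigma|$ are locally integrable. An admissible pair is a \emph{supersolution} if $-\dv\sigma\ge0$.

Admissibility is preserved by adding a constant to $u$ and by passing to $(-u,-\sigma)$. It is also preserved, with the same $A,\Lambda,\tau$, by the rescaling
\begin{equation}\label{scale}
u\mapsto R^{-1}u(x_0+R\,\cdot),\qquad\sigma\mapsto\sigma(x_0+R\,\cdot),\qquad\mu\mapsto R^{1-n}\mu(x_0+R\,\cdot).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $(u,\sigma)$ be admissible in $D$.

\noindent{\rm(i)} At a.e. point of $D$, and for all $T>0$ with $T\ge\tau$,
\begin{equation}\label{master}
\sigma\cdot\nabla u\ge\frac1\Lambda\big(b(T)|\nabla u|+T|\sigma|\big)-3Tb(T).
\end{equation}
{\rm(ii)} Let $\varphi\in W^{1,1}(D)$ have compact support, and assume that $A(|\nabla\varphi|/m)\in L^1(D)$ for some $m>0$. Then its mollifications $\varphi_\eps$ satisfy $\int\sigma\cdot\nabla\varphi_\eps\,dx\to\int\sigma\cdot\nabla\varphi\,dx$.
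\end{lemma}

\begin{proof}
For $s\ge0$ we have $A(s)\ge b(T)s-A(T)$, as is seen by distinguishing $s\ge T$ from $s<T$. Moreover, $\tA(s)\ge Ts-A(T)$ and $A(\tau)\le A(T)=Tb(T)$. This proves (i).

By the inequalities of Young and Jensen,
\[
|\sigma||\nabla\varphi_\eps|\le m\Lambda\Big(\tA(|\sigma|/\Lambda)+\big[A(|\nabla\varphi|/m)\big]_\eps\Big).
\]
The right-hand side converges in $L^1$ in a neighbourhood of the support of $\varphi$. Part (ii) follows from the generalized dominated convergence theorem.
\end{proof}

Part (ii) applies whenever $|\nabla\varphi|\le c(1+|\nabla u|)$, and this is the case for all test functions in Section \ref{sec:harnack}. For such $\varphi\ge0$ we thus have $\int\sigma\cdot\nabla\varphi\,dx\ge0$ if $(u,\sigma)$ is a supersolution. Similarly, $\int\sigma\cdot\nabla\varphi\,dx\le\mu(D)\sup\varphi$ if $-\dv\sigma\le\mu$ and $\mu\ge0$.

\subsection{Isoperimetric inequalities}

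Let $w\in W^{1,1}(B_r)$, $k\in\R$ and $h>0$. The Poincar\'e inequality for a truncation of $w$ gives De Giorgi's inequality
\begin{equation}\label{iso1}
h\,|B_r\cap\{w\le k\}|\,|B_r\cap\{w\ge k+h\}|\le c(n)\,r^{n+1}\int_{B_r\cap\{k<w<k+h\}}|\nabla w|\,dx .
\end{equation}
If $|B_r\cap\{w>k\}|\le\frac12|B_r|$, the Sobolev--Poincar\'e inequality gives
\begin{equation}\label{iso2}
h\,|B_r\cap\{w\ge k+h\}|^{1/n'}\le c(n)\int_{B_r\cap\{k<w<k+h\}}|\nabla w|\,dx .
\end{equation}

\section{Main results}

In this section $A$ is any $N$-function and \eqref{hp} is in force.

\subsection{Harnack inequality}

\begin{theorem}\label{thm:harnack}
There exists a constant $\kappa=\kappa(n,\Lambda)$, independent of $A$, with the following property. If $u\ge0$ is a weak solution to \eqref{eq} in $B_{\kappa R}$, with $\mu=0$, then
\begin{equation}\label{harnack}
\sup_{B_R}u\le\kappa R\,b^{-1}\Big(\kappa\,b\Big(\frac1R\inf_{B_R}u+\tau\Big)\Big).
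\end{equation}
\end{theorem}

\begin{remark}
If $A\in\nabla_2$ globally and $\tau=0$, then \eqref{harnack} yields the classical inequality $\sup_{B_R}u\le c\inf_{B_R}u$. For every other $A$ the classical inequality is false, and the form of \eqref{harnack} is the natural one.

Indeed, fix $L,\rho>1$ and $t>0$, and set $T=b^{-1}(Lb(t))$. Let $u=\rho t+tx_1$ and $c=L$ for $x_1\le0$. Let $u=\rho t+Tx_1$ and $c=1$ for $x_1>0$. Then $u$ solves
\[
\dv\big(c(x)b(|\nabla u|)\nabla u/|\nabla u|\big)=0,
\]
and \eqref{hp} holds with $\Lambda=2L$ and $\tau=0$. Moreover, $u>0$ in $B_\rho(0)$, $\inf_{B_1(0)}u\le\rho t$, and $\sup_{B_1(0)}u\ge b^{-1}(Lb(t))$. The quotient $b^{-1}(Lb(t))/t$ is bounded only if $A\in\nabla_2$ globally.
\end{remark}

\begin{example}
Let $\tau=0$. If $A(t)=t^p/p$, then \eqref{harnack} reads
\[
\sup_{B_R}u\le\kappa^{\frac p{p-1}}\inf_{B_R}u .
\]
This recovers at once the known behaviour of the Harnack constant as $p\to1$ (see \cite{MRS}) and as $p\to\infty$ (see \cite{KMV}). If $A(t)=t(e^t-1)$, the classical inequality holds, although $A\notin\Delta_2$. If $A(t)=t\log(1+t)$, then
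\[
\sup_{B_R}u\le\kappa R\Big[\Big(1+\frac1R\inf_{B_R}u\Big)^\kappa-1\Big].
\]
\end{example}

\subsection{Potential estimates}

For a measure $\mu\ge0$ and $\gamma>0$, define the Wolff potential
\[
\W^\mu_\gamma(x,R)=\int_0^Rb^{-1}\Big(\gamma\,\frac{\mu(B_r(x))}{r^{n-1}}\Big)dr .
\]

\begin{theorem}\label{thm:wolff}
There exists a constant $\kappa=\kappa(n,\Lambda)$, independent of $A$, such that the following holds.

\noindent{\rm(i)} If $\mu\ge0$ and $u\ge0$ is a weak solution to \eqref{eq} in $B_{\kappa R}$, then
\begin{equation}\label{wolff}
\W^\mu_{1/\kappa}(x,R)-2R\tau\ \le\ u(x)\ \le\ \kappa R\,b^{-1}\Big(\kappa\,b\Big(\frac1R\inf_{B_R}u+\tau\Big)\Big)+\W^\mu_\kappa(x,4R)
\end{equation}
at every Lebesgue point $x\in B_R$ of $u$.

\noindent{\rm(ii)} Let $u$ be a weak solution to \eqref{eq}, with no restriction on the signs of $u$ and $\mu$. If $B_{5R}\Subset\Om$ and $\W_\kappa^{|\mu|}(\cdot,4R)$ is bounded in $B_R$, then $u\in L^\infty(B_R)$. In particular, weak solutions are locally bounded when $\mu=0$.
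\end{theorem}

Thus, for nonnegative data and solutions, local boundedness is characterized by the Wolff potential, up to the value of the constant $\gamma$. Note that only solutions of locally finite energy are considered here.

\begin{example}
For $A(t)=t\log(1+t)$ and for $A(t)=t(e^t-1)$, the potential $\W^\mu_\gamma(x,R)$ equals, respectively,
\[
\int_0^R\Big(e^{\gamma r^{1-n}\mu(B_r(x))}-1\Big)dr\qquad\text{and}\qquad\int_0^R\log\big(1+\gamma r^{1-n}\mu(B_r(x))\big)\,dr .
\]
\end{example}

\subsection{Continuity}

\begin{theorem}\label{thm:cont}
Let $n\ge2$.

\noindent{\rm(i)} If \eqref{crit} holds, then every weak solution to \eqref{eq}, with $\mu=0$, has a continuous representative. If $A\in\nabla_2$ near infinity, this representative is locally H\"older continuous.

\noindent{\rm(ii)} If \eqref{crit} fails, then there exist a ball $B$, a constant $\Lambda$, a Borel function $c\colon B\to[1,\Lambda]$, and a bounded weak solution $u$ to \eqref{model} in $B$ which has no continuous representative. Moreover, $u$ minimizes $\int_Bc(x)A(|\nabla u|)\,dx$ with respect to compactly supported variations.
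\end{theorem}

In part (i), inequality \eqref{modulus} below provides a local modulus of continuity which depends on $u$ only through a bound for its oscillation. We make no claim about the optimality of that modulus.

\begin{example}
Let $A(t)=t^p(\log t)^\delta$ near infinity. If $p>1$, solutions are H\"older continuous, as is well known. If $p=1$ and $\delta>0$, then $\lambda_L(t)=t^{L^{-1/\delta}}$ for large $t$. Hence discontinuous minimizers exist, however large $\delta$ is.

Solutions are H\"older continuous for every $A\in\nabla_2$, including functions whose local growth rate oscillates between $t^2$ and arbitrarily high powers.

To locate the threshold, let $\gamma>0$ and
\[
A(t)=t^{1+(\log\log t)^{-\gamma}}\quad\text{near infinity}.
\]
Then $\lambda_L(t)/t=L^{-(1+o(1))(\log\log t)^\gamma}$. By Lemma \ref{lem:equiv}, condition \eqref{crit} holds if and only if $\gamma<1$. None of these functions satisfies the $\nabla_2$-condition.
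\end{example}

\subsection{Dirichlet, Neumann and Robin problems}

Let $\Om$ be a bounded Lipschitz domain. As in \cite{BCM}, consider the equation
\begin{equation}\label{eqB}
-\dv\big(\cA(x,u,\nabla u)\big)=\cB(x,u,\nabla u)\quad\text{in }\Om,
\end{equation}
with one of the boundary conditions
\begin{equation}\label{bc}
u=u_0\qquad\text{or}\qquad\cA(x,u,\nabla u)\cdot\nu=\cC(x,u)\qquad\text{on }\partial\Om .
\end{equation}
The Neumann problem corresponds to $\cC=0$. A weak solution is a function $u\in W^{1,1}(\Om)$ such that $\cA(x,u,\nabla u)\cdot\nabla u\in L^1(\Om)$ and
\[
\int_\Om\cA(x,u,\nabla u)\cdot\nabla\varphi\,dx=\int_\Om\cB(x,u,\nabla u)\varphi\,dx+\int_{\partial\Om}\cC(x,u)\varphi\,d\mathcal H^{n-1}
\]
for every Lipschitz function $\varphi$. In the Dirichlet case, $\varphi$ is required to vanish on $\partial\Om$, and the trace of $u$ must be $u_0$.

\begin{theorem}\label{thm:bvp}
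Let $u$ be a bounded weak solution to \eqref{eqB}--\eqref{bc}, with $u_0$ Lipschitz continuous. Assume that, for $|t|\le\sup|u|$, inequality \eqref{hp} holds and
\[
|\cB(x,t,\xi)|\le c_0|\cA(x,t,\xi)\cdot\xi|+f(x),\qquad|\cC(x,t)|\le c_0,
\]
where $c_0$ is a constant and $f\in L^q(\Om)$ for some $q>n$. If \eqref{crit} holds, then $u\in C(\overline\Om)$. If $A\in\nabla_2$ near infinity, then $u$ is H\"older continuous in $\overline\Om$.
\end{theorem}

Criteria for the boundedness of $u$, which allow for critical growth in $t$, are those of \cite{BCM}.

\section{Proofs of Theorems \ref{thm:harnack} and \ref{thm:wolff}}\label{sec:harnack}

Theorem \ref{thm:harnack} is the case $\mu=0$ of Theorem \ref{thm:wolff}(i). The latter rests upon five lemmas. In this section $C$ denotes constants depending only on $n$ and $\Lambda$. Balls are centred at the origin unless otherwise stated.

The first lemma is a critical mass estimate. The truncation is made along a fixed Lipschitz graph, so that no steep cut-off function appears.

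\begin{lemma}\label{lem:mass}
There exists $\eps_0=\eps_0(n,\Lambda)>0$ with the following property. Let $(u,\sigma)$ be a supersolution in $B_2$ with $u\ge0$, and let $t>\inf_{B_1}u+\tau$. Then $|B_2\cap\{u<2t\}|\ge\eps_0$.
\end{lemma}

\begin{proof}
Let $0\le\psi\le1$ be such that $\psi=1$ in $B_1$, $\psi=0$ outside $B_{3/2}$, and $|\nabla\psi|\le2$. Set $w=(2t\psi-u)_+$, and $E_s=\{w>s\}$ for $s\ge0$. The test function $(w-s)_+$ gives
\[
\int_{E_s}\sigma\cdot\nabla u\,dx\le4t\int_{E_s}|\sigma|\,dx .
\]
Apply \eqref{master} with $T=4\Lambda t$. The terms containing $|\sigma|$ cancel, and we obtain $\int_{E_s}|\nabla u|\,dx\le12\Lambda^2t|E_s|$. Hence $\int_{E_s}|\nabla w|\,dx\le16\Lambda^2t|E_s|$.

By the H\"older and Sobolev inequalities, the function $y(s)=\int(w-s)_+\,dx$ satisfies $y(s)\le Ct|E_s|^{1+1/n}$. Since $y'(s)=-|E_s|$ a.e., we have
\[
-\big(y^{\frac1{n+1}}\big)'\ge\tfrac1{n+1}(Ct)^{-\frac n{n+1}}\quad\text{as long as }y>0 .
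\]
Therefore $\sup w\le(n+1)(Ct)^{\frac n{n+1}}y(0)^{\frac1{n+1}}\le Ct|E_0|^{1/n}$. On the other hand, $\sup w\ge2t-\inf_{B_1}u>t$, and $E_0\subset B_2\cap\{u<2t\}$.
\end{proof}

The next lemma replaces Moser's logarithmic estimate.

\begin{lemma}\label{lem:log}
For every $\eps>0$ there exists $K=K(n,\Lambda,\eps)\ge5$ with the following property. Let $(u,\sigma)$ be a supersolution in $B_K$ with $u\ge0$, and let $t>\inf_{B_1}u+\tau$. Then there exists $k\le Kb^{-1}(Kb(t))$ such that
\begin{equation}\label{logconcl}
|B_5\cap\{u>k\}|\le\eps\qquad\text{and}\qquad\int_{B_5\cap\{u\le k\}}|\sigma|\,dx\le Kb(t).
\end{equation}
\end{lemma}

\begin{proof}
For $s\ge0$, set
\[
T(s)=b^{-1}\big(e^{2\Lambda s}b(t)\big),\qquad h(s)=\int_0^sT(z)\,dz .
\]
Then $h$ is a $C^1$ bijection of $[0,\infty)$, and $h'=T\ge t$. Define
\[
v=h^{-1}(u),\qquad Z=\frac{\sigma}{b(T(v))}=\frac{e^{-2\Lambda v}\sigma}{b(t)} .
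\]
Since $\nabla u=T(v)\nabla v$, inequality \eqref{master} with $T=T(v(x))$ becomes
\begin{equation}\label{Zv}
Z\cdot\nabla v\ge\frac1\Lambda\big(|\nabla v|+|Z|\big)-3 .
\end{equation}

Let $J\ge3$, to be chosen later, and assume that $K>\Lambda(J+6)$. Let $\chi$ be a smooth nonincreasing function such that $\chi=1$ in $(-\infty,J+5]$, $\chi=0$ in $[J+6,\infty)$, and $|\chi'|\le2$. The function
\[
\varphi=e^{-2\Lambda v-|x|}\,\chi\big(v+|x|/\Lambda\big)
\]
is nonnegative and compactly supported in $B_K$. With $\chi$ and $\chi'$ evaluated at $v+|x|/\Lambda$, we have
\[
\sigma\cdot\nabla\varphi=b(t)e^{-|x|}\Big[-\chi\,\Big(2\Lambda Z\cdot\nabla v+Z\cdot\frac x{|x|}\Big)+\chi'\,\Big(Z\cdot\nabla v+\frac1\Lambda Z\cdot\frac x{|x|}\Big)\Big].
\]
By \eqref{Zv}, the expression multiplying $-\chi$ is at least $|\nabla v|+|Z|-6\Lambda$. The expression multiplying $\chi'$ is at least $-3$. Since $\int\sigma\cdot\nabla\varphi\,dx\ge0$ and $-2\le\chi'\le0$, it follows that
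\[
\int_{B_K} e^{-|x|}\chi\,\big(|\nabla v|+|Z|\big)dx\le(6\Lambda+6)\int_{\R^n}e^{-|x|}dx .
\]
Now $\chi=1$ in $B_5\cap\{v\le J\}$. Thus
\begin{equation}\label{logest}
\int_{B_5\cap\{v\le J\}}\big(|\nabla v|+|Z|\big)dx\le C,
\end{equation}
where $C$ does not depend on $J$.

As $h(2)\ge2t$, Lemma \ref{lem:mass} gives $|B_5\cap\{v\le2\}|\ge\eps_0$. By \eqref{iso1} and \eqref{logest},
\[
|B_5\cap\{v\ge J\}|\le\frac C{J-2}.
\]
Choose $J=J(n,\Lambda,\eps)$ so that the right-hand side does not exceed $\eps$, and set $k=h(J)$. Then $k\le Jb^{-1}(e^{2\Lambda J}b(t))$. Moreover, \eqref{logest} bounds the integral in \eqref{logconcl} by $Ce^{2\Lambda J}b(t)$. It remains to take $K$ large enough.
\end{proof}

We now show that a superlevel set of small measure carries a small part of the flux.

\begin{lemma}\label{lem:tail}
For every $\delta\in(0,1)$ there exists $\eps=\eps(n,\Lambda,\delta)\in(0,|B_1|/2)$ with the following property. Let $(u,\sigma)$ be admissible in $B_2$, let $k\in\R$ be such that $|B_2\cap\{u>k\}|\le\eps$, and let $G>0$ be such that $G\ge b(\tau)$. Assume that either
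\begin{itemize}
\item[(a)] $-\dv\sigma\ge0$ and $\int_{B_2\cap\{u\le k\}}|\sigma|\,dx\le G$, or
\item[(b)] $-\dv\sigma\le\mu$ for some $\mu\ge0$, and $\mu(B_2)+\int_{B_2\cap\{u>k\}}|\sigma|\,dx\le G$.
\end{itemize}
Then
\begin{equation}\label{tailconcl}
\int_{B_1\cap\{u>k\}}|\sigma|\,dx\le\delta G\qquad\text{and}\qquad\big|B_1\cap\{u>k+b^{-1}(G/\eps)\}\big|\le4^{-n}\eps .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a single layer.} Fix $1\le r<R\le2$, $l\ge k$, $\theta\in(0,1]$, and $T>0$ with $T\ge\tau$. Set
\[
h=\frac{\theta(R-r)T}{4\Lambda},\qquad S=B_r\cap\{l<u\le l+h\},\qquad m=|B_R\cap\{u>l\}| .
\]
Let $\Gamma=\int_{B_R\cap\{u\le l\}}|\sigma|\,dx$ in case (a), and $\Gamma=G$ in case (b). We claim that
\begin{equation}\label{layer}
\int_S\Big(\frac{b(T)}T|\nabla u|+|\sigma|\Big)dx\le6\Lambda\,b(T)\,m+\theta\,\Gamma .
\end{equation}
Let $0\le\psi\le1$ be compactly supported in $B_R$, with $\psi=1$ in $B_r$ and $|\nabla\psi|\le2/(R-r)$. Then $h|\nabla\psi|\le\theta T/(2\Lambda)$.

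In case (a), use the test function $(h\psi-(u-l)_+)_+$. Its gradient equals $h\nabla\psi$ a.e. in $\{u\le l\}$, equals $h\nabla\psi-\nabla u$ a.e. in $E=\{l<u\le l+h\psi\}$, and vanishes a.e. elsewhere. Hence
\[
\int_E\sigma\cdot\nabla u\,dx\le\frac{\theta T}{2\Lambda}\Big(\int_E|\sigma|\,dx+\Gamma\Big).
\]
Estimate the left-hand side from below by \eqref{master}, and absorb the integral of $|\sigma|$ over $E$. Since $S\subset E$ and $|E|\le m$, inequality \eqref{layer} follows.

In case (b), use the test function $\psi\min\{(u-l)_+,h\}$. As $R-r\le1$, it gives
\[
\int_{\{l<u\le l+h\}}\psi\,\sigma\cdot\nabla u\,dx\le h\mu(B_2)+\frac{2h}{R-r}\int_{B_2\cap\{u>l\}}|\sigma|\,dx\le\frac{\theta T}{2\Lambda}G .
\]
Multiplying \eqref{master} by $\psi$ and integrating over $\{l<u\le l+h\}$ yields \eqref{layer} again.

\emph{Step 2: iteration.} Let $\gamma=\delta/(16\Lambda)$, and assume that $\eps\le\gamma$ and $\eps<|B_1|/2$. For $j\ge0$, set
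\[
r_j=1+2^{-j},\quad\theta_j=\gamma2^{-j},\quad M_j=\eps4^{-nj},\quad T_j=b^{-1}\Big(\frac{\theta_jG}{M_j}\Big),\quad h_j=\frac{\theta_j(r_j-r_{j+1})T_j}{4\Lambda}.
\]
Since $\theta_j\ge M_j$, we have $T_j\ge\tau$. Define $k_0=k$, $k_{j+1}=k_j+h_j$, and $S_j=B_{r_{j+1}}\cap\{k_j<u\le k_{j+1}\}$. We prove by induction that
\begin{equation}\label{ind}
|B_{r_j}\cap\{u>k_j\}|\le M_j\qquad\text{and}\qquad\int_{S_i}|\sigma|\,dx\le8\Lambda\theta_iG\quad\text{for }i<j .
\end{equation}
For $j=0$ this is our assumption. Suppose that it holds for some $j$. The set $B_{r_j}\cap\{k<u\le k_j\}$ is covered by $S_0,\dots,S_{j-1}$, and $\sum_i8\Lambda\theta_i=\delta$. Hence, with $R=r_j$ and $l=k_j$, we have $\Gamma\le2G$ in both cases. By \eqref{layer},
\[
\int_{S_j}\Big(\frac{b(T_j)}{T_j}|\nabla u|+|\sigma|\Big)dx\le6\Lambda\theta_jG+2\theta_jG\le8\Lambda\theta_jG .
\]
This gives the second part of \eqref{ind} for $i=j$. It also gives $\int_{S_j}|\nabla u|\,dx\le8\Lambda T_jM_j$. Owing to \eqref{iso2},
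\[
|B_{r_{j+1}}\cap\{u>k_{j+1}\}|\le\Big(\frac{CT_jM_j}{h_j}\Big)^{n'}\le\Big(\frac{C\,4^jM_j}\gamma\Big)^{n'}=\Big(\frac{C\eps}\gamma\Big)^{n'}4^{-nj}.
\]
The last quantity is at most $M_{j+1}$ if $\eps$ is small enough, depending on $n,\Lambda,\delta$. This proves \eqref{ind}.

Since $M_j\to0$, the sets $S_j$ cover $B_1\cap\{u>k\}$ up to a null set. This yields the first inequality in \eqref{tailconcl}. The second one follows from \eqref{ind} with $j=1$, because $h_0\le T_0\le b^{-1}(G/\eps)$.
\end{proof}

For the rest of this section, $\eps$ is the constant of Lemma \ref{lem:tail} for $\delta=2^{-n-1}$, and $K$ is the constant of Lemma \ref{lem:log} for this $\eps$. Both depend only on $n$ and $\Lambda$.

\begin{lemma}\label{lem:flux}
Let $(u,\sigma)$ be a supersolution in $B_K$ with $u\ge0$, and let $\mu=-\dv\sigma$. Then
\begin{equation}\label{flux}
\int_{B_3}|\sigma|\,dx+\mu(B_2)\le C\,b\Big(\inf_{B_1}u+\tau\Big).
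\end{equation}
\end{lemma}

\begin{proof}
Let $t>\inf_{B_1}u+\tau$, and let $k$ be as in Lemma \ref{lem:log}. For $|z|\le3$ we have $B_2(z)\subset B_5$. Hence Lemma \ref{lem:tail}(a) applies in $B_2(z)$ with $G=Kb(t)$, and $\int_{B_1(z)}|\sigma|\,dx\le2Kb(t)$. The ball $B_3$ is covered by a number, depending only on $n$, of such balls $B_1(z)$. Thus $\int_{B_3}|\sigma|\,dx\le Cb(t)$.

Testing $\mu=-\dv\sigma$ with a cut-off function gives $\mu(B_2)\le2\int_{B_3}|\sigma|\,dx$. To conclude, let $t$ decrease to $\inf_{B_1}u+\tau$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $(u,\sigma)$ be admissible in $B_2(x)$, with $-\dv\sigma\le\mu$, where $\mu\ge0$ is a finite measure in $B_4(x)$. Assume that $x$ is a Lebesgue point of $u$. Let $k\in\R$ and $G>0$ be such that
\[
|B_2(x)\cap\{u>k\}|\le\eps,\qquad G\ge b(\tau),\qquad G\ge\int_{B_2(x)}|\sigma|\,dy .
\]
Then $u(x)\le k+2b^{-1}(CG)+\W^\mu_C(x,4)$.
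\end{lemma}

\begin{proof}
For $j\ge0$, set
\[
\rho_j=2^{-j},\qquad D_j=B_{2\rho_j}(x),\qquad\mu_j=\rho_j^{1-n}\mu(D_j),\qquad G_j=\max\{G,\mu_0,\dots,\mu_j\}.
\]
Define $k_0=k$ and $k_{j+1}=k_j+\rho_jb^{-1}(2G_j/\eps)$. We claim that
\begin{equation}\label{ind2}
|D_j\cap\{u>k_j\}|\le\eps\rho_j^n\qquad\text{and}\qquad\int_{D_j\cap\{u>k_j\}}|\sigma|\,dy\le G_j\rho_j^n .
\end{equation}
This holds for $j=0$. Assume it for some $j$, and rescale $D_j$ to $B_2$ by \eqref{scale}. Lemma \ref{lem:tail}(b), with $2G_j$ in place of $G$, gives
\[
\int_{D_{j+1}\cap\{u>k_j\}}|\sigma|\,dy\le2^{-n}G_j\rho_j^n=G_j\rho_{j+1}^n,\qquad|D_{j+1}\cap\{u>k_{j+1}\}|\le4^{-n}\eps\rho_j^n .
\]
Hence \eqref{ind2} holds for $j+1$.

Since $\eps<|B_2|$ and $x$ is a Lebesgue point, \eqref{ind2} implies that $u(x)\le\sup_jk_j$. Moreover,
\[
\sup_jk_j-k\le\sum_{j\ge0}\rho_j\Big[b^{-1}\Big(\frac{2G}\eps\Big)+\sum_{i\le j}b^{-1}\Big(\frac{2\mu_i}\eps\Big)\Big]=2b^{-1}\Big(\frac{2G}\eps\Big)+\sum_{i\ge0}2\rho_i\,b^{-1}\Big(\frac{2\mu_i}\eps\Big).
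\]
For $2\rho_i<r<4\rho_i$ we have $\mu_i\le4^{n-1}r^{1-n}\mu(B_r(x))$. Therefore the last sum does not exceed $\W_C^\mu(x,4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wolff}]
Set $\sigma=\cA(x,u,\nabla u)$. By \eqref{scale}, we may assume that $R=1$ and that the balls are centred at the origin. Let $x\in B_1$ be a Lebesgue point of $u$.

(i) Let $t>\inf_{B_1}u+\tau$, and let $k$ be as in Lemma \ref{lem:log}. Since $B_2(x)\subset B_3$, Lemma \ref{lem:flux} allows us to apply Lemma \ref{lem:point} with $G=Cb(t)$. We obtain
\[
u(x)\le Kb^{-1}(Kb(t))+2b^{-1}(Cb(t))+\W_C^\mu(x,4).
\]
Letting $t$ decrease to $\inf_{B_1}u+\tau$ yields the upper bound in \eqref{wolff}, for large $\kappa$.

For the lower bound, assume that $\kappa\ge K+1$. Set $r_j=K^{-j}$ and $m_j=\inf_{B_{r_j}(x)}u$ for $j\ge-1$. Then $0\le m_{j-1}\le m_j\le u(x)$. After rescaling, Lemma \ref{lem:flux} applies to $u-m_{j-1}$ in $B_{r_{j-1}}(x)$. It gives
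\[
r_j^{1-n}\mu(B_{r_j}(x))\le C\,b\Big(\frac{m_j-m_{j-1}}{r_j}+\tau\Big)\quad\text{for }j\ge0 .
\]
If $\kappa\ge CK^{n-1}$, it follows that
\[
\int_{r_{j+1}}^{r_j}b^{-1}\Big(\frac{\mu(B_r(x))}{\kappa\,r^{n-1}}\Big)dr\le m_j-m_{j-1}+r_j\tau .
\]
Summing over $j\ge0$ gives $\W^\mu_{1/\kappa}(x,1)\le u(x)+2\tau$.

(ii) Choose $k$ so large that $|B_3\cap\{|u|>k\}|\le\eps$, and let $G=1+b(\tau)+\int_{B_3}|\sigma|\,dy$. Lemma \ref{lem:point}, applied to $(u,\sigma)$ and to $(-u,-\sigma)$, gives $|u(x)|\le k+2b^{-1}(CG)+\W_C^{|\mu|}(x,4)$.
\end{proof}

\section{Proof of Theorem \ref{thm:cont}}

Part (i) is a consequence of the next lemma. Two different fluxes are allowed in it, with a view to Theorem \ref{thm:bvp}.

\begin{lemma}\label{lem:osc}
Let $u\in L^\infty_{\rm loc}(D)$, and assume that $(u,\sigma_1)$ and $(-u,\sigma_2)$ are supersolutions in $D$ for some fields $\sigma_1,\sigma_2$. If \eqref{crit} holds, then $u$ has a continuous representative. If $A\in\nabla_2$ near infinity, then this representative is locally H\"older continuous.
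\end{lemma}

\begin{proof}
Let $K$ now be the constant of Lemma \ref{lem:log} for $\eps=|B_5|/3$. Fix a ball $B_R\Subset D$, and set $\omega(r)=\osc_{B_r}u$. We claim that
\begin{equation}\label{decay}
\omega(r)\le\omega(Kr)-r\,\lambda_K\Big(\frac{\omega(Kr)}{2Kr}\Big)+r\tau\quad\text{if }Kr\le R .
\end{equation}
By \eqref{scale}, we may assume that $r=1$. One of the two nonnegative functions $u-\inf_{B_K}u$ and $\sup_{B_K}u-u$ is at least $\omega(K)/2$ on half of $B_5$. Call it $w$, and apply Lemma \ref{lem:log} to $w$. By the first inequality in \eqref{logconcl}, we must have $k\ge\omega(K)/2$. Hence $\omega(K)/2\le Kb^{-1}(Kb(t))$ for every $t>\inf_{B_1}w+\tau$. This means that
\[
\inf_{B_1}w\ge\lambda_K\Big(\frac{\omega(K)}{2K}\Big)-\tau .
\]
Since $\omega(1)\le\omega(K)-\inf_{B_1}w$, inequality \eqref{decay} follows.

Let $r_j=K^{-j}R$. Suppose that $\omega(r_J)\ge\omega_0>0$, and set $t_j=\omega_0/(2Kr_j)$. Summing \eqref{decay} gives $\sum_{j=1}^Jr_j\lambda_K(t_j)\le\omega(R)+R\tau$. Moreover,
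\[
\int_{t_{j-1}}^{t_j}\lambda_K(t)\,\frac{dt}{t^2}\le\frac{\lambda_K(t_j)}{t_{j-1}}=\frac{2K^2}{\omega_0}\,r_j\lambda_K(t_j).
\]
Therefore
\begin{equation}\label{modulus}
\int_{\omega_0/(2KR)}^{\omega_0/(2Kr_J)}\lambda_K(t)\,\frac{dt}{t^2}\le\frac{2K^2}{\omega_0}\big(\omega(R)+R\tau\big).
\end{equation}
Under \eqref{crit}, Lemma \ref{lem:equiv} shows that the left-hand side diverges as $J\to\infty$. Thus $\omega(r)\to0$ as $r\to0$, locally uniformly with respect to the centre, and $u$ has a continuous representative.

If $A\in\nabla_2$ near infinity, then there exist $c\in(0,1)$ and $t_*>0$ such that $\lambda_K(t)\ge ct-t_*$ for $t\ge0$. In this case \eqref{decay} gives
\[
\omega(r)\le\Big(1-\frac c{2K}\Big)\omega(Kr)+(t_*+\tau)r,
\]
and H\"older continuity follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
(i) By Theorem \ref{thm:wolff}(ii), the solution $u$ is locally bounded. Apply Lemma \ref{lem:osc} with $\sigma_1=-\sigma_2=\cA(x,u,\nabla u)$.

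(ii) It suffices to treat $n=2$, since variables on which nothing depends can be added. We use Cartesian coordinates $(x,y)$ and polar coordinates $(r,\theta)$, and write $\nabla^\perp\psi=(-\psi_y,\psi_x)$. We shall construct $u$ together with a stream function $\psi$ of its flux. The gradient of $u$ will be of order $1/r$ in two opposite sectors, and of the much smaller order $\lambda_L(1/r)$ in the other two. This layout is that of the classical linear example in \cite{PS}.

By Lemma \ref{lem:equiv}, there exists $L>1$ such that $\lambda=\lambda_L$ satisfies
\begin{equation}\label{lam}
\int_0\lambda(1/z)\,dz<\infty\qquad\text{and}\qquad\lim_{t\to\infty}\lambda(t)/t=0 .
\end{equation}
In what follows, $\simeq$ means equality up to positive factors bounded above and below in terms of $L$.

\emph{Step 1: a smooth version of $b(1/y)$.} By \eqref{lam}, there exists $t_*$ such that $\lambda(L^2t)\le t$ for $t\ge t_*$. In other words, $b(L^2t)\le Lb(t)$ for $t\ge t_*$. Iterating this inequality gives
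\begin{equation}\label{slow}
b(zt)\le Lz^{1/2}b(t)\quad\text{for }z\ge1\text{ and }t\ge t_* .
\end{equation}
In particular, by \eqref{conj}, $A'(t)\simeq b(t)$ for $t\ge t_*$. For $y>0$, define
\[
g(y)=\int_0^\infty\frac{db(t)}{1+ty}=\int_0^\infty\frac{b(z/y)}{(1+z)^2}\,dz .
\]
The function $g$ is smooth, and
\[
-g'(y)=\int_0^\infty\frac{t\,db(t)}{(1+ty)^2}>0,\qquad\frac14b(1/y)\le\big(yg(y)\big)'=\int_0^\infty\frac{db(t)}{(1+ty)^2}\le g(y).
\]
Together with \eqref{slow}, these formulas show that
\begin{equation}\label{g}
g(y)\simeq\big(yg(y)\big)'\simeq b(1/y)\quad\text{for small }y .
\end{equation}
They also show that $g$ and $-g'$ decrease, whereas $yg$ and $-y^2g'$ increase. Consequently, the function $q=-g/g'$ satisfies
\begin{equation}\label{q}
q(y)\ge y,\qquad\tfrac12\,q(y)\le q(s)\le4q(y)\quad\text{for }y\le s\le2y .
\end{equation}

\emph{Step 2: the upper sector.} In the sector $\Sigma=\{\frac\pi6\le\theta\le\frac\pi2\}$, define $s=s(x,y)\ge y$ by
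\[
\int_y^sq(z)\,dz=\frac{x^2}2 .
\]
The function $s$ is smooth. By \eqref{q} we have $y\le s\le r\le2y$. Moreover, $\nabla s=(x,q(y))/q(s)$, whence $|\nabla s|\simeq1$. Set
\[
U=\frac\pi6+\int_0^{s(x,y)}\lambda(1/z)\,dz,\qquad V=x\,g(y).
\]
Then $\nabla^\perp V=-g'(y)\,(x,q(y))$ is a positive multiple of $\nabla U$. For small $r$,
\begin{equation}\label{UV}
|\nabla U|\simeq\lambda(1/s)=o(1/r),\qquad|\nabla V|\simeq b(1/r).
\end{equation}
Since $\lambda(t)\to\infty$ and $b(\lambda(t))=b(t)/L$, inequality \eqref{slow} gives
\begin{equation}\label{AU}
A'(|\nabla U|)\simeq b\big(\lambda(1/s)\big)\simeq b(1/r)\quad\text{for small }r .
\end{equation}

\emph{Step 3: the interface.} If $R$ is small, then $\frac\pi6<U<\frac\pi3$ and $|\partial_\theta U|\le\frac12$ in $\Sigma\cap B_R$. For $0<r<R$, the equation $\theta=U$ therefore has a unique solution $\theta=\vartheta(r)$ in $\Sigma$. It lies in $(\frac\pi6,\frac\pi3)$. By the implicit function theorem and \eqref{UV}, $\vartheta$ is of class $C^1$ and $\vartheta'(r)=o(1/r)$.

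Let $\Psi(r)$ be the value of $V$ at the point with polar coordinates $(r,\vartheta(r))$. We have
\[
\Psi'=\partial_rV+\vartheta'\,\partial_\theta V,\qquad\partial_rV=\cos\theta\,\big(yg(y)\big)',\qquad|\partial_\theta V|\le r|\nabla V| .
\]
After decreasing $R$, we infer from \eqref{g} and \eqref{UV} that
\begin{equation}\label{Psi}
\Psi'(r)\simeq b(1/r)\simeq A'(1/r)\quad\text{for }0<r<R .
\end{equation}

\emph{Step 4: conclusion.} In the first quadrant of $B_R$, define
\[
(u,\psi)=\begin{cases}(\theta,\Psi(r))&\text{if }0\le\theta\le\vartheta(r),\\(U,V)&\text{if }\vartheta(r)\le\theta\le\frac\pi2 .\end{cases}
\]
Both functions are continuous across the interface. Also, $u=0$ on $\{y=0\}$ and $\psi=0$ on $\{x=0\}$. Extend $u$ to be even in $x$ and odd in $y$. Extend $\psi$ to be odd in $x$ and even in $y$.

The resulting functions are bounded, and locally Lipschitz continuous in $B_R\setminus\{0\}$. Moreover, $|\nabla u|=O(1/r)$ and, by \eqref{slow}, $|\nabla\psi|=O(r^{-1/2})$. Hence $u,\psi\in W^{1,1}(B_R)$. The field $\sigma=\nabla^\perp\psi$ is divergence free in $B_R$, and $\sigma\cdot\nabla u=O(r^{-3/2})$ is integrable.

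In the region $\theta<\vartheta(r)$ we have $\sigma=r\Psi'(r)\nabla\theta$. Together with Step 2, this shows that $\sigma$ is a positive multiple of $\nabla u$ a.e. in the first quadrant. The reflections preserve this property. By \eqref{UV}, \eqref{AU} and \eqref{Psi}, the function $c=|\sigma|/A'(|\nabla u|)$ satisfies $c\simeq1$ a.e. in $B_R$. After multiplying $\psi$ by a constant and modifying $c$ on a null set, we have $1\le c\le\Lambda$ for some $\Lambda$. Thus $u$ is a weak solution to \eqref{model}. Since $u=\theta$ for $|\theta|<\frac\pi6$, it has no continuous representative.

Finally, let $\varphi\in W^{1,1}(B_R)$ have compact support, with $A(|\nabla u+\nabla\varphi|)\in L^1(B_R)$. Then $A(|\nabla\varphi|/2)\in L^1(B_R)$, so that $\int\sigma\cdot\nabla\varphi=0$ by Lemma \ref{lem:basic}(ii). By convexity,
\[
c\,A(|\nabla u+\nabla\varphi|)\ge c\,A(|\nabla u|)+\sigma\cdot\nabla\varphi .
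\]
Integrating this inequality proves the minimality of $u$.
\end{proof}

\section{Proof of Theorem \ref{thm:bvp}}

We first record that admissibility is stable under bounded perturbations. In this section, $C$ may depend on all the data.

\begin{lemma}\label{lem:stab}
Let $(u,\sigma)$ be admissible. Let $w$ be a Lipschitz function, $H$ a bounded vector field, and $e$ a measurable function such that $1/M\le e\le M$ for some $M\geq1$. Set $u'=u-w$ and $\sigma'=e\sigma+H$. Then $(u',\sigma')$ is admissible, with different constants $\Lambda$ and $\tau$, and
\begin{equation}\label{stab}
\sigma'\cdot\nabla u'\ge\frac1{2M}\,\sigma\cdot\nabla u-C .
\end{equation}
\end{lemma}

\begin{proof}
We have $\sigma'\cdot\nabla u'=e\,\sigma\cdot\nabla u+O(1+|\sigma|+|\nabla u|)$, which is locally integrable. Also, $\sigma\cdot\nabla u\ge-A(\tau)$. Since $A$ and $\tA$ are superlinear, \eqref{adm} implies that $|\sigma|+|\nabla u|\le\eta\,\sigma\cdot\nabla u+C(\eta)$ for every $\eta>0$. This proves \eqref{stab}.

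By convexity, if $\Lambda'$ is large enough, then
\[
A(|\nabla u'|/\Lambda')+\tA(|\sigma'|/\Lambda')\le\frac1{2M}\Big(A(|\nabla u|/\Lambda)+\tA(|\sigma|/\Lambda)\Big)+C .
\]
The conclusion follows from \eqref{adm} and \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bvp}]
\emph{Step 1: interior points.} Let $(u,\sigma)$ be admissible in a ball $D$, with $u$ bounded. Assume that
\begin{equation}\label{natural}
-\dv\sigma=F\quad\text{in }D,\qquad|F|\le c_1\,\sigma\cdot\nabla u+f_1,\qquad0\le f_1\in L^q(D).
\end{equation}
This is the situation at interior points of $\Om$, because $|\sigma\cdot\nabla u|\le\sigma\cdot\nabla u+2A(\tau)$.

Let $0\le\varphi\in C_c^\infty(D)$. The functions $e^{\pm c_1u}\varphi$ can be used as test functions in \eqref{natural}, by Lemma \ref{lem:basic}(ii) and dominated convergence. They give
\[
-\dv\big(e^{c_1u}\sigma\big)\le Cf_1,\qquad-\dv\big(e^{-c_1u}\sigma\big)\ge-Cf_1 .
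\]
Since $q>n$, the gradient $H$ of the Newtonian potential of $Cf_1$ is bounded, and $-\dv H=Cf_1$. By Lemma \ref{lem:stab}, the pairs
\[
\big(u,\;e^{-c_1u}\sigma+H\big)\qquad\text{and}\qquad\big(-u,\;-e^{c_1u}\sigma+H\big)
\]
are supersolutions in $D$. Hence Lemma \ref{lem:osc} applies to $u$.

\emph{Step 2: boundary points.} Near a boundary point, $\Om$ is the epigraph of a Lipschitz function $\phi$. The map $\Phi(x)=(x',x_n-\phi(x'))$ is bi-Lipschitz and has Jacobian $1$. Replace $u$ by $u\circ\Phi^{-1}$, and the flux $\sigma$ by $(\nabla\Phi\,\sigma)\circ\Phi^{-1}$. This preserves $\sigma\cdot\nabla u$, and it changes $|\sigma|$ and $|\nabla u|$ by bounded factors. We may thus assume that $\Om$ agrees with $\{x_n>0\}$ in a ball $D$ centred at the origin.

For the Robin and Neumann problems, the boundary term has the form
\[
\int_{\{x_n=0\}}\gamma(x')\varphi\,dx'=-\int_{\{x_n>0\}}\gamma(x')\,\partial_n\varphi\,dx
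\]
for $\varphi\in C_c^\infty(D)$, with $\gamma$ bounded. It disappears if $\sigma$ is replaced by $\sigma+\gamma e_n$. We then extend $u$ and the right-hand side of the equation evenly across $\{x_n=0\}$, and reflect $\sigma$ in the same way as $\nabla u$.

For the Dirichlet problem, we extend $u_0$ to a Lipschitz function in $\R^n$ and replace $u$ by $u-u_0$, which has zero trace. We then extend this function and the right-hand side oddly, and again reflect $\sigma$ in the same way as the gradient.

In either case, splitting a test function into its even and odd parts shows that the extended equation holds in $D$. By Lemma \ref{lem:stab}, the extended pair is admissible and satisfies \eqref{natural} for suitable $c_1$ and $f_1$. Step 1 and a finite covering of $\overline\Om$ complete the proof.
\end{proof}

\end{document}
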